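# Polynomial mixing of the Weil–Petersson flow, and effective ergodicity in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil–Petersson geodesic flow has polynomial decay of correlations on every moduli space $\mathcal M_{g,n}$, with an exponent independent of $g$ and $n$. This answers a question of Burns, Masur, Matheus and Wilkinson. We also prove that on every smooth closed rank one manifold of nonpositive curvature the Liouville measure is ergodic, with a logarithmic rate. If the metric is real-analytic, the flow mixes polynomially. The proofs use neither Pesin theory nor symbolic dynamics.

## 1. Results

Throughout, $\varphi_t$ is the geodesic flow on the unit tangent bundle $SM$, and $\mu$ is the Liouville probability measure. We write $\|f\|_{\rm Lip}=\sup|f|+\operatorname{Lip}f$, using the Sasaki metric.

### The Weil–Petersson flow

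Burns, Masur and Wilkinson [BMW] proved that the Weil–Petersson (WP) flow is ergodic and Bernoulli. Burns, Masur, Matheus and Wilkinson [BMMW2] proved that it mixes exponentially when $3g-3+n=1$. For $3g-3+n>1$ they showed that a decay rate $t^{-\gamma}$ for $C^1$ observables forces $\gamma\le10$, and asked whether the flow mixes polynomially [BMMW1]; see also [GM]. To my knowledge, no rate was known in any of these cases.

**Theorem 1.** *There is an absolute constant $\gamma>0$ with the following property. Whenever $3g-3+n\ge1$, there is $C=C(g,n)$ such that the WP flow on $T^1\mathcal M_{g,n}$ satisfies*
$$\Big|\int f_1\cdot f_2\circ\varphi_t\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|\le Ct^{-\gamma}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}\qquad(t\ge1).\tag{1.1}$$

The observables need not have compact support. Together with [BMMW1], this shows that the decay is exactly of polynomial type in every non-exceptional moduli space. Our $\gamma$ is small, and we do not determine the optimal exponent.

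### Closed manifolds

A manifold of nonpositive curvature has *rank one* if some geodesic carries no nonzero parallel normal Jacobi field. The vectors tangent to such geodesics form the open *regular set*. On a closed rank one manifold the flow is ergodic on the regular set [Pe, BB, Bu]. Ergodicity on all of $SM$ is a long-standing problem.

Liu and Liu [LL] proved ergodicity for real-analytic metrics. F. Rodriguez Hertz, J. Rodriguez Hertz and Wu [RRW] proved it for surfaces; see also Lefeuvre [Le]. The authors of [RRW] also announce an extension to higher dimensions, with the proof deferred to a forthcoming paper. These ergodicity theorems are qualitative. Polynomial mixing is known for special surfaces with rotationally symmetric necks [LMM].

**Theorem 2.** *Let $M$ be a closed connected $C^\infty$ rank one manifold of nonpositive curvature, of dimension at least two.*

*(a) For all $f\in C^2(SM)$ and $T\ge2$,*
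$$\Big\|\frac1T\int_0^Tf\circ\varphi_t\,dt-\int f\,d\mu\Big\|_{L^2}\le \frac{C\|f\|_{C^2}}{\sqrt{\log T}}.$$
*In particular, $\mu$ is ergodic and the regular set has full measure.*

*(b) If the metric is real-analytic, then (1.1) holds for some $\gamma=\gamma(M)>0$.*

Part (a) gives an independent proof of ergodicity in every dimension, and adds a rate.

### Method

Theorems 1 and 2(b) follow from one criterion, Theorem 3. Its proof replaces Hopf's argument by integration by parts. The unstable component of a smooth vector field has a well-behaved divergence, although the unstable bundle is rough. Ruelle [Ru] used this fact for uniformly hyperbolic systems. Here it comes from a convexity identity for Riccati solutions, (3.7). A pigeonhole argument, modelled on the Rokhlin–Sinai proof of the K-property, then gives the rate.

Theorem 2(a) is proved in Section 6, independently of Sections 3–5. We take the Fourier transform in the fibres of $TM$ and apply the Pestov identity in the dual variable, with a bounded multiplier of Morawetz type.

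## 2. A criterion for polynomial mixing

Let $M$ be a connected Riemannian manifold of dimension $m+1\ge2$ and nonpositive curvature. Let $X$ generate $\varphi_t$. Write $R(a,b,c,d)=\langle R(a,b)c,d\rangle$ and $\mathcal K(v)=-R(\cdot,v)v\ge0$. Normal Jacobi fields satisfy $J''=\mathcal KJ$.

A vector in $T_vSM$ is written $(a,e,e')\in\mathbb R\oplus v^\perp\oplus v^\perp$. It corresponds to the Jacobi field with $J(0)=av+e$ and $J'(0)=e'$. Functions on $M$ are also regarded as functions on $SM$.

**Theorem 3.** *Let $M$ have finite volume; it may be incomplete. Suppose there are $b\ge1$ and Lipschitz functions $x:M\to(0,1]$ and $\kappa:SM\to[0,1]$, with $\kappa(-v)=\kappa(v)\le x(v)$, satisfying the following conditions. Put $S_\varepsilon=\{\kappa\ge\varepsilon\}$.*

**(H1)** *The sets $\{x\ge\varepsilon\}$ are compact, and*
$$\operatorname{vol}\{x\le\varepsilon\}\le C\varepsilon^4,\qquad |\nabla^jR|\le C_jx^{-j-2}\ \ (j\ge0),\qquad \operatorname{inj}\ge cx^b.$$

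**(H2)** *We have $\mu\{\kappa\le\varepsilon\}\le C\varepsilon^{1/b}$. Every normal Jacobi field along the geodesic of $v$ that vanishes at some negative time satisfies $\langle J'(0),J(0)\rangle\ge\kappa(v)|J(0)|^2$.*

**(H3)** *For small $\varepsilon$ and smooth $h$ on $SM$ with $|h|\le2$,*
$$\Big\|h-\int h\Big\|_1\le C\varepsilon^{1/b}+C\varepsilon^{-b}\int_{S_\varepsilon}|\nabla h|.$$

*Then (1.1) holds, with $\gamma>0$ depending only on $b$.*

In Sections 3 and 4, constants $C,c$ may depend on all the data. Exponents $B$ depend only on $b$. Both may change from line to line.

For $L\ge1$, (H1) gives
$$\mu\Big\{v:\inf_{|t|\le L}x(\varphi_tv)\le\delta\Big\}\le CL\delta^3.\tag{2.1}$$
Indeed, such an orbit either starts in $\{x\le2\delta\}$ or spends time at least $c\delta$ there, and the flow preserves $\mu$ wherever it is defined. In particular, almost every orbit is complete.

## 3. Finite-time stable and unstable bundles

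Fix $T\ge1$. **No constant below depends on $T$.** Let $\mathcal O^\pm$ be the open set of full measure on which $\varphi_{\pm T}$ is defined.

For $v\in\mathcal O^-$, let $U(v)$ be the symmetric operator such that $J'(0)=U(v)J(0)$ for all normal Jacobi fields vanishing at $-T$. Put
$$E^u=\{(0,e,Ue)\},\qquad E^{cu}=\mathbb RX\oplus E^u.$$
Reversing time gives $E^s$ on $\mathcal O^+$. These bundles are smooth. We write $\nabla^uF,\nabla^{cu}F,\nabla^sF$ for the restrictions of $dF$ to them.

### Contraction

Put
$$x_t=x(\varphi_{-t}v),\qquad w_t(v)=\exp\Big(-\int_0^t\kappa(\varphi_{-s}v)\,ds\Big).$$
A normal Jacobi field vanishing at $-T$ satisfies
$$|J(-t)|+x_t|J'(-t)|\le Cw_t|J(0)|\qquad(0\le t\le T).\tag{3.1}$$
The bound on $J$ follows from (H2). Riccati comparison on an interval of length $\min(cx_t,T-t)$ gives
$$|J'(-t)|\le\big(C/x_t+1/(T-t)\big)|J(-t)|.$$
When $T-t\le1$, convexity of $|J|$ gives $|J(-t)|\le(T-t)|J(1-T)|$. This proves (3.1).

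By Jensen's inequality and (H2),
$$\int w_t\,d\mu\le\int e^{-t\kappa}\,d\mu\le C(1+t)^{-1/b}.\tag{3.2}$$
Since $x^{-1}\in L^2$, Cauchy–Schwarz gives, for $0\le t\le T$,
$$\|\nabla^u(f\circ\varphi_{-t})\|_1+\|\nabla^s(f\circ\varphi_t)\|_1\le C(1+t)^{-1/(2b)}\operatorname{Lip}f.\tag{3.3}$$

### Roughness

Let $E$ be a smooth subbundle of the tangent bundle. Its *roughness* $\operatorname{rg}E$ at a point is the least number such that
$$|\operatorname{tr}(P\,\nabla Z)|\le(\operatorname{rg}E)\,\|P\|\,|Z|$$
at that point, for every section $Z$ of $E$ and every projection $P$ with kernel $E$. The left side is tensorial in $Z$. Changing the connection by a tensor $\Gamma$ changes the roughness by at most $C|\Gamma|$.

Suppose the tangent bundle splits as $E_1\oplus E_2$, with projections $P_1,P_2$. Write a vector field as $W=W_1+W_2$. Then
$$\operatorname{div}W_1=\operatorname{tr}(P_1\nabla W)-\operatorname{tr}(P_1\nabla W_2)+\operatorname{tr}(P_2\nabla W_1),$$
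and so
$$|\operatorname{div}W_1|\le C\|P_1\|^2\big(|\nabla W|+(\operatorname{rg}E_1+\operatorname{rg}E_2)|W|\big).\tag{3.4}$$

**Proposition 4.** *Let $p=1+1/(32b)$. For $E=E^u,E^{cu},E^s$ we have $\|\operatorname{rg}E\|_{L^p(S_\varepsilon)}\le C\varepsilon^{-2}$.*

**Proof.** By time reversal it suffices to treat $E^u$ and $E^{cu}$.

*Step 1: reduction.* Use the direct sum connection on $\mathbb R\oplus v^\perp\oplus v^\perp$. It differs from the Sasaki connection by $O(x^{-2})$. Let $(e_j)$ be an orthonormal basis of $v^\perp$, and put $\hat e_j=(0,0,e_j)$. For a section $Z=(a,e,Ue)$ of $E$,
$$\operatorname{tr}(P\nabla Z)=\sum_j\langle(\nabla_{P\hat e_j}U)e,e_j\rangle.$$
Since $P\hat e_j-\hat e_j\in E$, we must bound the derivatives of $U$ along $E^{cu}$ and the quantity
$$d(e)=\sum_j\langle(\nabla_{\hat e_j}U)e,e_j\rangle,\qquad |e|=1.$$

*Step 2: variation of $U$.* In formulas along the geodesic, $v$ denotes its velocity. If the normal Jacobi fields $Y_1,Y_2$ vanish at $-T$, then
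$$\langle UY_1(0),Y_2(0)\rangle=\int_{-T}^0\big(\langle Y_1',Y_2'\rangle+\langle\mathcal KY_1,Y_2\rangle\big)\,dt.$$
Differentiate in a direction $Z\in T_vSM$ with Jacobi field $J$, keeping $Y_i(0)$ parallel in the bundle $v^\perp$. The terms containing variations of $Y_i$ vanish after integration by parts, by the Jacobi equation. We obtain
$$\langle(\nabla_ZU)Y_1(0),Y_2(0)\rangle=\int_{-T}^0\Phi(J,Y_1,Y_2)\,dt,\tag{3.5}$$
where
$$\Phi(J,Y_1,Y_2)=\langle\dot{\mathcal K}_JY_1,Y_2\rangle+R(J,v,Y_1,Y_2')+R(J,v,Y_2,Y_1'),$$
$$\dot{\mathcal K}_J=-(\nabla_JR)(\cdot,v)v-R(\cdot,J')v-R(\cdot,v)J'.$$
For unit $Z\in E^{cu}$, (3.1) and (H1) now give $|\nabla_ZU|\le C\int_0^Tw_tx_t^{-3}dt$.

*Step 3: the trace $d(e)$.* Let $Y,Y_j$ be the Jacobi fields that vanish at $-T$ and equal $e,e_j$ at $0$. Let $Z_j$ be the Jacobi field with $Z_j(0)=0$ and $Z_j'(0)=e_j$. The two Bianchi identities give
$$\Phi(J_1,J_2,J_3)-\Phi(J_2,J_1,J_3)=\frac d{dt}R(J_1,J_2,v,J_3).$$
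For the triple $(Z_j,Y,Y_j)$ the boundary terms vanish. Hence
$$d(e)=\sum_j\int_{-T}^0\Phi(Y,Z_j,Y_j)\,dt.$$

In a parallel frame, let $\mathbf Y,\mathbf Z$ be the matrices with columns $Y_j,Z_j$. For $-T<t<0$ set
$$U=\mathbf Y'\mathbf Y^{-1},\quad V=-\mathbf Z'\mathbf Z^{-1},\quad A=U+V,\quad D=U-V,\quad G=A^{-1}.$$
The matrices $U,V$ are symmetric and positive, and $V\ge1/|t|$. The Wronskian identity $\mathbf Y^\top\mathbf Z'-\mathbf Y'^\top\mathbf Z=I$ gives $\mathbf Z\mathbf Y^\top=-G$. Let $\Omega$ be the compression of $R(Y,v)$ to $v^\perp$. Then
$$\sum_j\Phi(Y,Z_j,Y_j)=-\operatorname{tr}(\dot{\mathcal K}_YG)-\operatorname{tr}(\Omega GD).$$

We now use Glaeser's inequality for nonnegative functions. Take a unit vector $y\perp v$. Transport $y,v$ in parallel along any unit speed geodesic through the base point, and put $k(s)=-R(y,v,v,y)$. For $|s|\le cx$ we have $0\le k\le Cx^{-2}$ and $|k''|\le Cx^{-4}$. Taylor's formula gives $|k'(0)|\le Cx^{-2}\sqrt{k(0)}$.

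Cauchy–Schwarz for the nonnegative form $-R(y,\cdot,\cdot,y)$ gives $|R(y,v,Y',y)|\le Cx^{-1}|Y'|\sqrt{k(0)}$. Thus
$$|\langle\dot{\mathcal K}_Yy,y\rangle|\le Cx^{-2}(|Y|+x|Y'|)\langle\mathcal Ky,y\rangle^{1/2}.$$
Apply this to an eigenbasis of $G$. With the Hilbert–Schmidt norm, we get
$$|d(e)|\le C\int_0^Tw_tx_t^{-2}\Psi(-t)^{1/2}dt,\qquad\Psi=\operatorname{tr}(G\mathcal KG)+|DG|^2.\tag{3.6}$$

*Step 4: a convexity identity.* The Riccati equations $U'=\mathcal K-U^2$ and $V'=V^2-\mathcal K$ give
$$G'=\tfrac12(DG+GD),\qquad D'=2\mathcal K-\tfrac12(A^2+D^2).$$
Therefore $(\operatorname{tr}G^2)'=2\operatorname{tr}(GDG)$, and
$$(\operatorname{tr}G^2)''=4\operatorname{tr}(G\mathcal KG)+|DG|^2+2|G^{1/2}DG^{1/2}|^2-m\ \ge\ \Psi-m.\tag{3.7}$$
Since $-A\le D\le A$, we have $|\operatorname{tr}(GDG)|\le\operatorname{tr}G\le m|t|$. Integration gives
$$\int_{-L}^0\Psi\,dt\le3mL\qquad(0<L\le T).$$

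Put $H_L=L^{-1}\int_0^Lx_t^{-4}dt\ge1$. Split the integrals of Steps 2 and 3 over $[0,2]$ and the intervals $[2L,4L]$, where $L=1,2,4,\dots$. Hölder's inequality gives
$$\operatorname{rg}E\le Cx^{-2}+C\sum_{L=1,2,4,\dots}L\,w_{2L}H_{4L}^{3/4}.\tag{3.8}$$

*Step 5: integrability.* It remains to show that the sum in (3.8) converges in $L^p(\kappa\mu)$. For $\lambda\ge1$, apply (2.1) with $\delta=1/(L\lambda)$:
$$\mu\{H_L>\lambda\}\le CL\delta^3+\lambda^{-1}\int_{x>\delta}x^{-4}d\mu\le C\lambda^{-1}\log(2L\lambda).$$
Hence $\int H_L^{14/15}d\mu\le C\log(2L)$.

For $0\le s\le L$ we have $H_{4L}(\varphi_sv)\le\frac54H_{5L}(\varphi_Lv)$. Moreover,
$$\int_0^L(\kappa w_{2L})(\varphi_sv)\,ds\le w_L(v)\int_0^L\kappa(\varphi_sv)\,e^{-\int_0^s\kappa(\varphi_uv)du}\,ds\le w_L(v).$$
Average over $s$, using the invariance of $\mu$. Then Hölder's inequality and (3.2) give
$$\int\kappa w_{2L}H_{4L}^{7/8}\le\frac CL\Big(\int w_L\Big)^{1/16}\Big(\int H_{5L}^{14/15}\Big)^{15/16}\le CL^{-1-1/(16b)}\log(2L).$$
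Since $3p/4\le7/8$, the $p$-th power of the $L^p(\kappa\mu)$ norm of the $L$-th term of (3.8) is at most $CL^{-1/(32b)}\log(2L)$. The norms are therefore summable over dyadic $L$. ∎

## 4. Proof of Theorem 3

A *past observable* is a function $F^-=f\circ\varphi_{-t}$, where $f$ is Lipschitz, $|f|\le2$ and $0\le t\le T$. *Future observables* $F^+$ are defined in the same way, using $\varphi_t$.

### Integration by parts

Observables may be discontinuous across orbits that leave $M$, so we truncate them. Let $\psi:\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ below $1$ and to $1$ above $2$. Put
$$\zeta_\delta^-(v)=\psi\Big(\delta^{-1}\min_{0\le t\le T}x_t\Big).$$
This function is Lipschitz with compact support in $\mathcal O^-$, and tends to $1$ almost everywhere as $\delta\to0$. By (3.1) and (2.1),
$$\|\nabla^{cu}\zeta_\delta^-\|_1\le CT\delta^2\longrightarrow0.$$
Define $\zeta_\delta^+$ similarly. We do each integration by parts below with $\zeta_\delta^\pm F^\pm$ in place of $F^\pm$, and then let $\delta\to0$. The resulting bounds involve only $\nabla^{cu}F^-$ and $\nabla^sF^+$, so they pass to the limit.

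For truncated observables, and a splitting $W=W^{cu}+W^s$ that is smooth near the intersection of their supports,
$$\int F^-\,WF^+=\int\big(F^-\,W^sF^+-F^+\,W^{cu}F^--F^-F^+\operatorname{div}W^{cu}\big).\tag{4.1}$$

### Smoothing

Let $\omega$ be the contact form on $SM$. Let $q$ be the quadratic form $q(a,e,e')=\langle e,e'\rangle$.

By (H1), we can cover $S_{\varepsilon/2}$ by the middle thirds of boundedly overlapping coordinate cubes in $S_{\varepsilon/4}$, of side $c\varepsilon^B$, with the following properties:

- The measure $\mu$ is a constant multiple of Lebesgue measure.
- The Sasaki and Euclidean metrics are uniformly comparable.
- The coefficients of the metric, $\omega$ and $q$ have $C^3$ norms at most $C\varepsilon^{-B}$.

To build the cubes, use normal coordinates on $M$ and an orthonormal frame, then change one coordinate to make the density constant.

Choose smooth $\chi_i\ge0$ supported in the middle halves of the cubes, with $C^3$ norms at most $C\varepsilon^{-B}$. We require $\sum\chi_i\le1$, with equality on $S_{\varepsilon/2}$.

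Given small $r>0$, take $\varepsilon=r^{\beta_0}$. Here $\beta_0=\beta_0(b)\le1/2$ is so small that each of the finitely many factors $\varepsilon^{-B}$ in this section is at most $r^{-1/2}$. Put $\beta=\beta_0/b$. Let $k_r$ be a standard even mollifier of radius $r$, and define
$$Q_rh=\sum_i\chi_i\,(k_r*h),\qquad Q_r^*h=\sum_ik_r*(\chi_ih).$$
Each convolution is taken in the corresponding cube. Then
$$Q_r1\le1,\qquad Q_r^*1\le1+Cr^{1/2},\qquad\|Q_r^*1-1\|_1\le Cr^\beta.$$
Thus $Q_r$ has norm at most $1+Cr^{1/2}$ on $L^1$ and on $L^2$. If $|h|\le2$, both $Q_rh$ and $Q_r^*h$ have Lipschitz constant at most $C/r$.

We also need transversality after a small translation. We have $q\ge0$ on $E^{cu}$. Over $S_{\varepsilon/4}$ we have $q(Z)\le-c\varepsilon^3|Z|^2$ on $E^s$, by (H2) and (3.1). Hence in each cube, for $|z|\le r$, the spaces $E^{cu}(y)$ and $E^s(y+z)$ are complementary, with angle at least $c\varepsilon^3$.

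**Lemma 5.** *For past and future observables,*
$$|\langle F^--Q_rF^-,F^+\rangle|\le Cr^\beta\big(1+\|\nabla^{cu}F^-\|_1+\|\nabla^sF^+\|_1\big).$$

**Proof.** The term $(1-\sum\chi_i)F^-$ contributes at most $C\varepsilon^{1/b}=Cr^\beta$. What remains is
$$\sum_i\int k_r(z)\big(c_i(0)-c_i(z)\big)\,dz,\qquad c_i(z)=\int F^-(y)\,(\chi_iF^+)(y+z)\,d\mu(y).$$
To differentiate $c_i$ in a constant unit direction $W$, apply (4.1) with the splitting $E^{cu}(y)\oplus E^s(y+z)$. Translation preserves Euclidean roughness. So (3.4) gives, for $|z|\le r$,
$$|\nabla c_i(z)|\le C\varepsilon^{-B}\int_{i\text{-th cube}}\big(1+|\nabla^{cu}F^-|+|\nabla^sF^+|+\operatorname{rg}E^{cu}+\operatorname{rg}E^s\big).$$
Multiply by $r$, sum over $i$, and use Proposition 4. ∎

**Lemma 6.** *Suppose that $\|F^+-F^-\|_1$, $\|\nabla^uF^-\|_1$ and $\|\nabla^sF^+\|_1$ are at most $\eta\le1$. Then*
$$\Big\|Q_rF^+-\int F^+\Big\|_1\le Cr^\beta+Cr^{-3}\eta^{1-1/p}.$$

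**Proof.** Let $W$ be smooth, supported in $S_{\varepsilon/4}$ and tangent to $\ker\omega$. Then $W=W^u+W^s$, with $W^u\in E^u$.

Apply (4.1) with $F^-$ replaced by $\zeta_\delta^-$, and let $\delta\to0$. Apply it again with $F^+$ replaced by $\zeta_\delta^+$. In the second case the left side is $-\int\zeta_\delta^+\operatorname{div}(F^-W)$, which tends to zero. Subtracting the two identities gives
$$-\int F^+\operatorname{div}W=\int\big(W^sF^++W^uF^--(F^+-F^-)\operatorname{div}W^u\big).$$
By (3.4), Proposition 4 and Hölder's inequality, the absolute value is at most $C\varepsilon^{-B}\eta^{1-1/p}\|W\|_{C^1}$.

Now drop the assumption that $W$ is tangent to $\ker\omega$. Put $h=\omega(W)$, and define $W'$ by
$$\iota_{W'}\big(\omega\wedge(d\omega)^m\big)=\omega\wedge dh\wedge(d\omega)^{m-1}.$$
Then $\omega(W')=0$ and $\operatorname{div}W'=Xh$. So $W-hX+W'$ is tangent to $\ker\omega$ and has the same divergence as $W$. For every smooth $W$ supported in $S_{\varepsilon/4}$, it follows that
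$$\Big|\int F^+\operatorname{div}W\Big|\le C\varepsilon^{-B}\eta^{1-1/p}\|W\|_{C^2}.\tag{4.2}$$

Let $Q_r(v,v')$ be the kernel of $Q_r$, and put $d=2m+1$. For $v\in S_\varepsilon$, differentiate the kernel in $v$ along the unit vector in the direction of $\nabla Q_rF^+(v)$. The resulting function of $v'$ has mean zero, because $Q_r1=1$ near $v$. It is supported in a cube of side $Cr$ about $v$, and its derivatives of order $j\le2$ are $O(r^{-d-1-j})$.

Integrating one coordinate at a time, write this function as $\operatorname{div}W_v$. The field $W_v$ is supported in such a cube and satisfies $|\nabla^jW_v|\le Cr^{-d-j}$ for $j\le2$. Put $W=\int_{S_\varepsilon}W_v\,d\mu(v)$. Then
$$\|W\|_{C^2}\le Cr^{-2},\qquad\int_{S_\varepsilon}|\nabla Q_rF^+|=\int F^+\operatorname{div}W.$$
The lemma follows from (4.2), (H3) and $|\int Q_rF^+-\int F^+|\le Cr^\beta$. ∎

### The pigeonhole argument

Let $f,g$ be real, with $\|f\|_{\rm Lip},\|g\|_{\rm Lip}\le1$ and $\int f=0$. For large $t$ put
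$$T=t,\qquad\tau=\sqrt t,\qquad r=\tau^{-1/(4b)},\qquad Q=Q_r,\qquad f_s=f\circ\varphi_{-s}.$$

Let $0\le s\le T$ and $\tau\le s'\le T$. By (3.3), $\|\nabla^{cu}f_s\|_1\le C$. If $|h|\le2$ and $\operatorname{Lip}h\le C/r$, then (3.3) also gives
$$\|\nabla^s(h\circ\varphi_{s'})\|_1+\|\nabla^u(h\circ\varphi_{-s'})\|_1\le Cr.\tag{4.3}$$
So Lemma 5 gives, for every small $r_1$,
$$|\langle f_s-Q_{r_1}f_s,\,h\circ\varphi_{s'}\rangle|\le Cr_1^\beta.\tag{4.4}$$
Take $r_1=r$ and $h=Q_{r_2}^*h_0$, where $|h_0|\le1$ and $r_2\ge r$ is small. By duality,
$$\big\|Q_{r_2}\big(f_{s+s'}-(Qf_s)\circ\varphi_{-s'}\big)\big\|_1\le Cr^\beta.\tag{4.5}$$

Put $a_k=Qf_{2k\tau}$. Since $\|a_k\|_2\le1$, some integer $0\le k<\tau/4$ satisfies
$$\|a_k\|_2^2-\|a_{k+1}\|_2^2\le4/\tau.$$
Let $F=a_k\circ\varphi_{-2\tau}$. By (4.5), $\|a_{k+1}-QF\|_1\le Cr^\beta$. Hence
$$\|F-Q^*QF\|_2^2\le\|F\|_2^2-\|QF\|_2^2+Cr^{1/2}\le Cr^\beta.$$
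Together with (4.3), this shows that
$$F^-=a_k\circ\varphi_{-\tau},\qquad F^+=(Q^*QF)\circ\varphi_\tau$$
satisfy the hypotheses of Lemma 6 with $\eta=Cr^{\beta/2}$. Their means are $O(r^{\beta/2})$.

Choose $r_2=r^{\beta(1-1/p)/8}$. Lemma 6 gives $\|Q_{r_2}F^\pm\|_1\le Cr_2^\beta$. By (4.5),
$$\|Q_{r_2}f_s\|_1\le Cr_2^\beta\qquad\text{for }s=(2k+1)\tau\le t-\tau.$$
Finally, (4.4) with $r_1=r_2$ and $h=g$ gives
$$|\langle f,g\circ\varphi_t\rangle|=|\langle f_s,g\circ\varphi_{t-s}\rangle|\le Cr_2^\beta.$$
The right side is $Ct^{-\gamma}$, with $\gamma>0$ depending only on $b$. ∎

## 5. Proof of Theorem 1

Let $M$ be the quotient of Teichmüller space by a torsion-free subgroup of finite index in the mapping class group. It suffices to prove (1.1) on $M$. In terms of the hyperbolic lengths $\ell_\alpha$ of simple closed geodesics, put
$$x=\min(1,\text{systole})^{1/2},\qquad\sigma=\prod_{\ell_\alpha<1}\ell_\alpha,\qquad\kappa=c\sigma^5.$$
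We verify the hypotheses of Theorem 3 with $b=5$.

We use two standard facts [Ma, W2].

1. When $\ell_\alpha\le1$, we have $|\nabla\ell_\alpha^{1/2}|\le C$. So $x$ and $\sigma$ are Lipschitz, and $|\nabla\log\sigma|\le C/x$.
2. The manifold $M$ is a finite union of open sets, each finitely covered by a domain $(0,\delta)^k\times\mathbb T^k\times(\text{ball})$ on which the metric is comparable to
$$\sum_{j=1}^k(dx_j^2+x_j^6d\theta_j^2)+|dz|^2.$$
Here the $x_j^2$ are comparable to the lengths of the pinching curves, and all other lengths are bounded below.

The volume density in these domains is comparable to $\prod x_j^3$. This gives $\operatorname{vol}\{x\le\varepsilon\}\le C\varepsilon^4$ and $\int\sigma^{-1}d\mu<\infty$. Hence $\mu\{\kappa\le\varepsilon\}\le C\varepsilon^{1/5}$. The sets $\{x\ge\varepsilon\}$ are compact by Mumford's theorem.

Polynomial bounds for the derivatives of the curvature appear in [BMW]. We need the scale-invariant exponents.

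**Lemma 7.** *We have $|\nabla^jR|\le C_jx^{-j-2}$ for all $j\ge0$.*

**Proof.** We use the Fischer–Tromba description of Teichmüller space. Fix a hyperbolic surface $(\Sigma,h_0)$, and let $\mathcal H$ be the space of real parts of integrable holomorphic quadratic differentials. The map $k\mapsto[h_0+k]$ is a smooth chart near $0\in\mathcal H$. For $k\in\mathcal H$,
$$\|k\|_{C^3}\le C\|k\|_\infty\le Cx^{-1}\|k\|_2.\tag{5.1}$$
The first inequality is Cauchy's estimate. The second follows from the mean value inequality on unit balls, whose covering multiplicity outside the cusps is $O(x^{-2})$, and from the Schwarz lemma in the cusps.

Put $h=h_0+k$. The complete hyperbolic metric conformal to $h$ is $e^{2u}h$, where $\Delta_hu=K_h+e^{2u}$. On the hyperbolic plane, $\Delta-2$ is invertible between the bounded Hölder spaces $C^{2,1/2}$ and $C^{0,1/2}$. The implicit function theorem on that plane shows that $u$ depends smoothly on $k\in C^3$ near zero. The derivative bounds do not depend on $\Sigma$, and $u$ descends to $\Sigma$ by uniqueness.

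The WP norm of an infinitesimal deformation is the $L^2$ norm of its harmonic projection. So, up to a universal factor, the squared norm of $e\in\mathcal H$ at the point $k$ is
$$\min_{V\in H^1(T\Sigma)}\int_\Sigma\big|(e+\mathcal L_Vh)^\circ\big|_h^2\,e^{2u}\,dA_h.$$
Here ${}^\circ$ denotes the trace-free part. The integral is a quadratic form in $(e,V)\in L^2\oplus H^1$. It depends smoothly on $k\in C^3$, with uniform derivative bounds. At $k=0$ it is uniformly coercive in $V$, by Bochner's formula:
$$\int|(\mathcal L_Vh_0)^\circ|^2=2\int\big(|\nabla V|^2+|V|^2\big).$$
The minimum is a Schur complement of this form, so it also has uniformly bounded derivatives at $k=0$.

By (5.1), in WP-orthonormal linear coordinates on $\mathcal H$, the $j$-th derivatives of the metric coefficients at zero are $O(x^{-j})$. Finally, $\nabla^jR$ at zero is a universal polynomial of weight $j+2$ in these derivatives. ∎

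By the local model, a ball of radius $cx^3$ has volume comparable to that of a Euclidean ball. Lemma 7 and the local injectivity radius estimate of Cheeger–Gromov–Taylor [CGT] give $\operatorname{inj}\ge cx^3$. This proves (H1).

Wolpert [W3] bounded the sectional curvatures above by $-c\sigma^7$. That bound would suffice with a larger $b$. The next one has a short proof.

**Lemma 8.** *All sectional curvatures are at most $-c\sigma^4$.*

**Proof.** Let $\mathcal G(z,z')\ge ce^{-2d(z,z')}$ be the kernel of the positive operator $-2(\Delta-2)^{-1}$ on $\Sigma$. Write $(f_1,f_2)=\iint\mathcal G(z,z')f_1(z)f_2(z')$.

Represent an orthonormal pair of tangent vectors by harmonic Beltrami differentials $\nu_1,\nu_2$ of unit $L^2$ norm. Write $\nu_1\bar\nu_2=f+ih$, so that $\int f=0$. By the Tromba–Wolpert formula [W1], the sectional curvature is a fixed negative multiple of
$$(|\nu_1|^2,|\nu_2|^2)-(f,f)+3(h,h).$$
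The last term is nonnegative. The first two terms together equal $\iint\mathcal G\,\Xi$, where
$$\Xi(z,z')=\tfrac12\big(|\nu_1(z)\nu_2(z')|^2+|\nu_1(z')\nu_2(z)|^2\big)-f(z)f(z')\ge0.$$

Remove from $\Sigma$ cusp neighbourhoods of a fixed small area, obtaining $\Sigma_0$. By the Fourier expansion in a cusp, the area can be chosen so that the removed part carries at most a quarter of the mass of each $|\nu_i|^2$. Then
$$\iint_{\Sigma_0\times\Sigma_0}\Xi\ge(3/4)^2-(1/4)^2=1/2.$$
The collar lemma gives $\operatorname{diam}\Sigma_0\le C+2\log(1/\sigma)$. So $\mathcal G\ge c\sigma^4$ on $\Sigma_0\times\Sigma_0$. ∎

Along a segment of length $cx$, the function $\sigma$ changes by a bounded factor. Consider a normal Jacobi field vanishing at time $-T$. If $T\ge cx$, Lemma 8 and Riccati comparison give $\langle J',J\rangle\ge c\sigma^4x|J|^2$ at time $0$. If $T<cx$, nonpositive curvature gives $\langle J',J\rangle\ge|J|^2/T$. Since $x\ge\sigma$, this proves (H2).

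For (H3), first let $h$ be a function on $M$. For $0<a\le\delta/2$,
$$\int_a^\delta|h|\,s^3ds\le C\int_a^\delta|h'|\,s^3ds+C\int_{\delta/2}^\delta|h|\,s^3ds.$$
In a model domain, the set $\{\prod x_j\ge\varepsilon'\}$ is preserved when any $x_j$ is increased. Apply the inequality to $h-h_*$ on this set, successively in $x_1,\dots,x_k$, where $h_*$ is a constant. The remaining integral lies in a fixed compact connected domain of $M$, where the usual Poincaré inequality applies. Taking $h_*$ to be the mean over that domain, we get
$$\int_{\kappa\ge C\varepsilon}|h-h_*|\le C\int_{\kappa\ge\varepsilon}|\nabla h|.$$
For a function on $SM$, apply this to its fibre average, and use the Poincaré inequality on each fibre. The set $\{\kappa<C\varepsilon\}$ has measure $O(\varepsilon^{1/5})$, so (H3) follows.

Since $b=5$ for all $(g,n)$, Theorem 3 gives Theorem 1. ∎

## 6. Proof of Theorem 2(a)

In this section $M$ is closed, functions may be complex, and $\|\cdot\|$ is the $L^2$ norm.

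### A truncated Pestov inequality

For a function $a$ on $SM$, let $\nabla^va$ and $\nabla^ha$ be its vertical and normal horizontal gradients. Both take values in $v^\perp$. The full horizontal gradient is $\nabla^Ha=(Xa)v+\nabla^ha$. The standard commutation relations, dual to the Jacobi equation, are
$$\nabla^vX=X\nabla^v+\nabla^h,\qquad\nabla^hX=X\nabla^h+\mathcal K\nabla^v;\tag{6.1}$$
see [PSU]. Put $[a]^2=\|\nabla^va\|^2+\|\nabla^ha\|^2$, and define Hermitian forms
$$B_0(a,b)=\langle\nabla^va,\nabla^hb\rangle+\langle\nabla^ha,\nabla^vb\rangle,\qquad B_{j+1}(a,b)=B_j(Xa,b)+B_j(a,Xb).$$
Write $B_j(a)=B_j(a,a)$.

By (6.1) and the invariance of $\mu$, each $B_j$ is the integral of a smooth Hermitian form in $(\nabla^va,\nabla^ha)$. Hence $|B_j(a)|\le C_j[a]^2$. For $j=1$ we get the Pestov identity:
$$B_1(a)=2\|\nabla^ha\|^2+2\langle\mathcal K\nabla^va,\nabla^va\rangle\ge2\|\nabla^ha\|^2.\tag{6.2}$$

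We have $[a\circ\varphi_t]\le e^{C|t|}[a]$ and
$$(\lambda\mp X)^{-1}a=\int_0^\infty e^{-\lambda t}a\circ\varphi_{\pm t}\,dt.$$
So for $\lambda\ge N_0$, with $N_0$ large, these resolvents preserve $C^2$. Also, $\lambda(\lambda\pm X)^{-1}$ and $X(\lambda\pm X)^{-1}$ are uniformly bounded for $[\,\cdot\,]$.

For $\Lambda\ge N_0$ define
$$\mathcal A_\Lambda=\int_\Lambda^\infty X(\lambda^2-X^2)^{-1}d\lambda.$$
Applied to a smooth function, the integral converges in $C^2$. In the spectral representation $X=is$, the operator $\mathcal A_\Lambda$ is $i\arctan(s/\Lambda)$. It is therefore skew-adjoint, with norm at most $\pi/2$.

**Lemma 9.** *If $N_0$ is large enough, then for smooth $a$ and $\tilde a=\Lambda(\Lambda-X)^{-1}a$,*
$$\operatorname{Re}B_0(a,\mathcal A_\Lambda a)\ge\frac1{4\Lambda}\|\nabla^h\tilde a\|^2-\frac C{\Lambda^3}\|\nabla^va\|^2.$$

**Proof.** Put $h=(\lambda^2-X^2)^{-1}a$ and $k=(\lambda^2-X^2)^{-2}a$, so that $\partial_\lambda h=-2\lambda k$. Let
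$$E(\lambda)=\lambda^3B_1(h)+\lambda B_1(Xh).$$
We claim that
$$2\operatorname{Re}B_0(a,Xh)=\lambda^2B_1(h)-B_1(Xh)=-E'(\lambda)-2\lambda^2\big(\lambda^2B_3(k)-B_3(Xk)\big).\tag{6.3}$$
The first equality follows from $a=\lambda^2h-X^2h$. For the second, let $X_1,X_2$ denote the commuting operations of applying $X$ in the first and second arguments of $B_1(k,k)$. Then $E'+\lambda^2B_1(h)-B_1(Xh)$ corresponds to $2\lambda^2$ times the polynomial
$$2(\lambda^2-X_1^2)(\lambda^2-X_2^2)-(\lambda^2+X_1X_2)(2\lambda^2-X_1^2-X_2^2).$$
This polynomial equals $-(X_1+X_2)^2(\lambda^2-X_1X_2)$, which proves (6.3).

Integrate (6.3) over $[\Lambda,\infty)$, noting that $E(\lambda)\to0$ as $\lambda\to\infty$. At $\lambda=\Lambda$ we have $\tilde a=\Lambda(\Lambda h+Xh)$. Since $B_1\ge0$,
$$E(\Lambda)\ge\frac{B_1(\tilde a)}{2\Lambda}\ge\frac{\|\nabla^h\tilde a\|^2}{\Lambda}.$$
For $\lambda\ge\Lambda$ we have $k=\Lambda^{-1}(\Lambda-X)(\lambda^2-X^2)^{-2}\tilde a$. The resolvent bounds give
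$$\lambda[k]+[Xk]\le C\Lambda^{-1}\lambda^{-2}[\tilde a].$$
So the terms with $B_3$ have integral at most $C\Lambda^{-3}[\tilde a]^2$ in absolute value.

Finally, (6.1) gives $\Lambda\nabla^va=(\Lambda-X)\nabla^v\tilde a-\nabla^h\tilde a$. Since $X$ is skew-symmetric,
$$\|\nabla^v\tilde a\|\le\|\nabla^va\|+\Lambda^{-1}\|\nabla^h\tilde a\|.$$
For large $N_0$, the part of the error containing $\nabla^h\tilde a$ is absorbed by the main term. ∎

### The fibrewise Fourier transform

Write points of $TM$ as $\xi=\rho e$, with $\rho>0$ and $e\in SM$, and use the measure $\rho^md\rho\,d\mu$. For a function $u$ on $TM$, put $u_\rho(e)=u(\rho e)$.

Fix a real $\chi\in C_c^\infty(1,2)$ with $\int\chi^2\rho^md\rho=1$. For a function $g$ on $SM$, let $\mathcal Fg$ be the unitary Fourier transform, in each tangent space, of $\chi(|v|)g(v/|v|)$. Thus $\mathcal F$ is an isometry from $L^2(SM)$ into $L^2(TM)$. It commutes with $\nabla^H$, because parallel transport is orthogonal.

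**Proposition 10.** *Let $g$ be smooth, $u=\mathcal Fg$ and $N\ge N_0$. Put*
$$\Lambda(\rho)=(N^4+\rho^2)^{1/4},\qquad\tilde u_\rho=\Lambda(\Lambda-X)^{-1}u_\rho,\qquad e_N(\rho)=N\rho\Lambda^{-3}.$$
*Then*
$$\int_{TM}\frac{|\nabla^H\tilde u|^2}{(1+\rho)^3}\le CN\|Xg\|\|g\|+C\int_{TM}e_N\big(|u|^2+|\nabla_\xi u|^2\big).\tag{6.4}$$

**Proof.** Take an orthonormal frame that is parallel at a given point, with horizontal lifts $H_i$. The geodesic vector field on $TM$ is $\sum v_iH_i$. The Fourier transform turns it into $iP$, where $P=\sum\partial_{\xi_i}H_i$. Hence $\|Pu\|\le2\|Xg\|$.

The function $u$ is Schwartz in the fibres. For a Lipschitz, rapidly decreasing test function $\phi$, integration by parts gives
$$-2\langle Pu,\phi\rangle=\langle\nabla_\xi u,\nabla^H\phi\rangle+\langle\nabla^Hu,\nabla_\xi\phi\rangle.$$
In polar coordinates,
$$\nabla_\xi u=(\partial_\rho u_\rho)e+\rho^{-1}\nabla^vu_\rho,\qquad\nabla^Hu=(Xu_\rho)e+\nabla^hu_\rho.$$
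Therefore
$$-2\langle Pu,\phi\rangle=\int_0^\infty\Big(\frac{B_0(u_\rho,\phi_\rho)}\rho+\langle\partial_\rho u_\rho,X\phi_\rho\rangle+\langle Xu_\rho,\partial_\rho\phi_\rho\rangle\Big)\rho^md\rho.\tag{6.5}$$

Choose
$$\phi_\rho=N\theta(\rho)\,\mathcal A_{\Lambda(\rho)}u_\rho,\qquad\theta(\rho)=\frac\rho{1+\rho},$$
and take real parts. The left side of (6.5) is at most $CN\|Xg\|\|g\|$.

Since $|\nabla^vu_\rho|\le\rho|\nabla_\xi u|$, Lemma 9 bounds the first term of the integrand below by
$$\frac{N}{4\Lambda(1+\rho)}\|\nabla^h\tilde u_\rho\|^2-Ce_N\|(\nabla_\xi u)_\rho\|^2.$$

In the other two terms, the contributions containing $\partial_\rho u_\rho$ have purely imaginary sum, because $\mathcal A_\Lambda$ is skew-adjoint and commutes with $X$. What remains is the quadratic form in $u_\rho$ with spectral multiplier
$$s\,\partial_\rho\big(N\theta\arctan(s/\Lambda)\big)=N\theta's\arctan(s/\Lambda)-N\theta\Lambda'\frac{s^2}{\Lambda^2+s^2}.$$
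We have $y\arctan y\ge y^2/(1+y^2)$ and $N\Lambda'=e_N/2$. So this form is at least
$$\frac{N}{\Lambda(1+\rho)^2}\|X\tilde u_\rho\|^2-e_N\|u_\rho\|^2.$$
Since $N/\Lambda\ge(1+\rho)^{-1/2}$, adding the two lower bounds gives (6.4). ∎

### Holonomy

**Lemma 11.** *If $M$ has rank one, then $\|h-\int h\|\le C\|\nabla^Hh\|$ for all $h\in C^1(SM)$.*

**Proof.** The universal cover is neither a Riemannian product nor a symmetric space of higher rank. By the theorems of de Rham and Berger–Simons [Si], the holonomy group is transitive on the unit sphere. So the smooth horizontal vector fields on $SM$ have a single orbit.

By the orbit theorem [Su], for each $v$ there is a composition $\Phi_{\mathbf t}$ of finitely many horizontal flows such that $\mathbf t\mapsto\Phi_{\mathbf t}(v)$ is a submersion at some $\mathbf t_0$. For $\mathbf t$ near $\mathbf t_0$,
$$\|h\circ\Phi_{\mathbf t}-h\|\le C\|\nabla^Hh\|.$$
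Averaging $h\circ\Phi_{\mathbf t}$ against a bump function in $\mathbf t$ gives an operator with smooth kernel on a neighbourhood of $v$. Finitely many such neighbourhoods cover $SM$.

If the lemma failed, there would be $h_j$ with mean zero, $\|h_j\|=1$ and $\|\nabla^Hh_j\|\to0$. By the preceding paragraph, a subsequence would converge in $L^2$ to a smooth function with zero horizontal gradient. That function is constant, has mean zero and has norm one, which is impossible. ∎

### Conclusion

By approximation we may assume that $f$ is smooth. We may also assume that $\int f=0$ and that $T$ is large. Put
$$A_Tf=\frac1T\int_0^Tf\circ\varphi_t\,dt,\qquad\eta=\|A_Tf\|,\qquad g=A_T^*A_Tf.$$
Then $\|g\|\le\eta$, $\|Xg\|\le2\eta/T$ and $\langle g,f\rangle=\eta^2$. For $u=\mathcal Fg$, Plancherel's theorem gives $\|u\|\le\eta$ and $\|\nabla_\xi u\|\le2\eta$.

For every $\rho>0$,
$$\int_0^\infty e_N(\rho)\,\frac{dN}N=\int_0^\infty(1+y^4)^{-3/4}dy<\infty.$$
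Average the right side of (6.4) over $N\in[T^{1/4},T^{1/2}]$ with respect to $dN/N$. For some $N$ in this range,
$$\int_{TM}(1+\rho)^{-3}|\nabla^H\tilde u|^2\le\frac{C\eta^2}{\log T}.$$

The Fourier transform commutes with averaging over spheres, so each $(\mathcal Ff)_\rho$ has mean zero on $SM$. Since $u_\rho=\tilde u_\rho-\Lambda^{-1}X\tilde u_\rho$, Lemma 11 gives
$$|\langle u_\rho,(\mathcal Ff)_\rho\rangle|\le C\|\nabla^H\tilde u_\rho\|\,\|(\mathcal Ff)_\rho\|.$$
Integrating in $\rho$, we obtain
$$\eta^2=\langle u,\mathcal Ff\rangle\le\frac{C\eta}{\sqrt{\log T}}\,\big\|(1+\rho)^{3/2}\mathcal Ff\big\|\le\frac{C\eta\,\|f\|_{C^2}}{\sqrt{\log T}}.$$
This is the claimed bound. Ergodicity follows because smooth functions are dense in $L^2$. The regular set is nonempty, open and invariant, so it has full measure. ∎

## 7. Proof of Theorem 2(b)

We apply Theorem 3 with $x\equiv1$, so (H1) is immediate. Using parallel transport along geodesics, set
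$$\mathcal D(v)=\det\int_0^1\mathcal K(\varphi_tv)\,dt,\qquad\kappa(v)=c\,\mathcal D(v)\mathcal D(-v).$$
An analytic determinant is also used in [LL] to detect the regular set.

The function $\mathcal D$ is analytic and nonnegative. It vanishes exactly when $\mathcal K$ annihilates a nonzero parallel normal field on $[0,1]$, and hence on all of $\mathbb R$ by analyticity. Thus $\{\kappa>0\}$ is the regular set. The standard sublevel estimate for a nonzero analytic function gives $\mu\{\kappa\le\varepsilon\}\le C\varepsilon^{1/b}$ for some $b$.

Let $J$ be a normal Jacobi field vanishing at $-T$, and let $e$ be the parallel field with $e(0)=J(0)$. If $T\ge1$, then
$$c\,\mathcal D(-v)|J(0)|^2\le\int_{-1}^0\langle\mathcal Ke,e\rangle\le C\int_{-1}^0\big(|J'|^2+\langle\mathcal KJ,J\rangle\big)\le C\langle J'(0),J(0)\rangle.$$
If $T<1$, then $\langle J'(0),J(0)\rangle\ge|J(0)|^2$. This proves (H2).

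Each component of the regular set is open and invariant, so by part (a) the regular set is connected. An analytic function on a closed manifold has finitely many critical values. For small $\varepsilon$, the gradient flow of $\kappa$ therefore retracts the regular set onto $S_{2\varepsilon}$. Hence $S_{2\varepsilon}$ is connected.

Cover $S_{2\varepsilon}$ by $O(\varepsilon^{-2m-1})$ balls of radius $c\varepsilon$ whose doubles lie in $S_\varepsilon$. Apply the Poincaré inequality on the doubled balls, and compare their averages along chains of intersecting balls. This gives (H3), after increasing $b$. Theorem 3 now applies. ∎
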